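\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,mathrsfs,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\DeclareMathOperator{\PIP}{PIP}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Cx}{\mathscr{C}}
\newcommand{\F}{\mathcal{F}}
\title{Two-dimensional Thompson groups: Finiteness properties of piecewise integral projective groups of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Thurston realised Thompson's groups $F$ and $T$ as groups of piecewise integral projective (PIP) homeomorphisms, a notion that makes sense in every dimension. We determine the finiteness properties of these groups in dimension two. For every compact surface, we construct a contractible complex of unimodular triangulations on which the PIP group acts with finite stabilisers, and we deduce that this group is of type $F_\infty$. We also prove that the orientation-preserving PIP group of the $2$-sphere, the direct analogue of $T$, is simple.
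\end{abstract}

\tableofcontents

\section{Introduction}

Thompson's groups $F$ and $T$ are usually defined by means of dyadic piecewise linear maps. Thurston found another description: they consist of the orientation-preserving homeomorphisms of the interval and of the circle that are piecewise given by integer matrices acting projectively. This description extends to every dimension, and leads to his groups of \emph{piecewise integral projective} homeomorphisms; see \cite[\S 7]{CFP}. Unlike Brin's higher-dimensional Thompson groups \cite{Brin}, which act on Cantor sets, these groups act on manifolds.

A group is \emph{of type $F_n$} if it has a classifying space with finite $n$-skeleton, and \emph{of type $F_\infty$} if this holds for all $n$. Types $F_1$ and $F_2$ mean finitely generated and finitely presented. The groups $F$ and $T$ are of type $F_\infty$ \cite{BG,Brown}, and $T$ is simple \cite[\S 5]{CFP}. The basic question about Thurston's groups is whether these properties persist beyond dimension one. To our knowledge, even finite generation has remained open for the triangle and for the $2$-sphere. In this article, we answer the question in dimension two.

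A \emph{rational polyhedron} $X$ is the space of rays from the origin contained in a finite union $\widehat X\subset\R^d$ of rational polyhedral cones. The main examples are the simplex $\Delta_n$, where $\widehat X=\R_{\geq 0}^{n+1}$, and the sphere $\Sp^n$, where $\widehat X=\R^{n+1}$.

\begin{definition}
A homeomorphism $X\to Y$ between rational polyhedra is \emph{PIP} if it is induced by a homeomorphism $\widehat X\to\widehat Y$ that is bijective on integer points and linear on each of finitely many rational polyhedral cones covering $\widehat X$. We write $\PIP(X)$ for the group of PIP homeomorphisms of $X$. A \emph{PIP surface} is a rational polyhedron homeomorphic to a compact connected surface, possibly non-orientable and possibly with boundary.
\end{definition}

Thus $\PIP(\Sp^n)$ is the group of piecewise $\GL_{n+1}(\Z)$ homeomorphisms of $\R^{n+1}$. With $+$ denoting the orientation-preserving subgroup, Thurston's observation reads $\PIP^+(\Delta_1)\simeq F$ and $\PIP^+(\Sp^1)\simeq T$.

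Our approach comes from the work of Genevois, Lonjou and Urech \cite{GLU} on braided Thompson groups. They build a complex out of finite unions of polygons endowed with a marking, and they filter it by the number of polygons. Going up in their complex is a rigid operation, which yields contractibility. Going down is flexible, because the marking may change, and this yields highly connected descending links. We construct a complex $\Cx(S)$ with the same two features for every PIP surface $S$. Its vertices are abstract triangulated surfaces marked by a PIP homeomorphism onto $S$. Going up is a toric blow-up, while the possibility of going down depends only on the combinatorics of the triangulation. The cells are no longer cubes, but Minkowski sums of secondary polytopes.

\begin{thm}\label{thm:contractible}
For every PIP surface $S$, the complex $\Cx(S)$ is contractible.
\end{thm}

A first application, which only uses connectedness, is the following.

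\begin{thm}\label{thm:simple}
The group $\PIP^+(\Sp^2)$ is simple.
\end{thm}

Our main result concerns finiteness properties.

\begin{thm}\label{thm:main}
For every PIP surface $S$, the group $\PIP(S)$ is of type $F_\infty$. In particular, $\PIP(\Delta_2)$ and $\PIP(\Sp^2)$ are finitely presented.
\end{thm}

So $\PIP^+(\Sp^2)$ is a simple group of type $F_\infty$ that contains both $T$ and $\SL_3(\Z)$. There is also a purely algebraic formulation. The free abelian lattice-ordered group of rank $n$ is the group of continuous piecewise linear homogeneous functions on $\R^n$ with integer coefficients (see \cite{Beynon}), so its automorphism group is $\PIP(\Sp^{n-1})$.

\begin{cor}
The automorphism group of the free abelian lattice-ordered group of rank three is of type $F_\infty$ and has a simple subgroup of index two.
\end{cor}

The closest earlier results come from toric geometry. The connectedness of $\Cx(S)$ is essentially the weak factorisation theorem for toric threefolds, due to Danilov \cite{Danilov} and extended to all dimensions by Morelli \cite{Morelli} and W\l odarczyk \cite{Wlo}. A proof of strong factorisation for toric threefolds has recently appeared in \cite{Oda}. These theorems produce paths between smooth fans, whereas we also need the relations between such paths and all the higher syzygies. We do not use them. For piecewise linear homeomorphisms of surfaces with real coefficients, the simplicity of the identity component, an uncountable group, is due to Nariman \cite{Nariman}.

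\paragraph{About the proofs.}
Any two decompositions of $S$ into rational convex polygons have a common regular subdivision. This reduces Theorem~\ref{thm:contractible} to a statement about the regular subdivisions of a fixed decomposition. These are parametrised by a convex space of weights, so every sphere of unimodular subdivisions bounds a ball of possibly singular ones. We resolve the whole ball at once, without changing its boundary. This is a several-parameter version of Morelli's $\pi$-desingularisation. As in Danilov's work, the process terminates because lattice polytopes in $\R^3$ with no integer points other than their vertices have width one.

For Theorem~\ref{thm:main}, we filter $\Cx(S)$ by the number of vertices. The general scheme goes back to Brown \cite{Brown} and Stein \cite{Stein}. Here the height is not a Morse function, because flips preserve it and a large triangulation may admit no blow-down at all. However, Euler's formula provides many vertices of small degree, and each of them can be erased after a few flips. These erasures play the role of descending edges.

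Both the width-one theorem and Euler's formula are specific to our dimension, and we make no claim about $\PIP(\Sp^n)$ for $n\geq3$.

\paragraph{Organisation of the article.}
Section~\ref{sec:tilings} introduces tilings and regular subdivisions. In Section~\ref{sec:complex}, we construct $\Cx(S)$ and prove Theorem~\ref{thm:contractible}. Theorems~\ref{thm:simple} and~\ref{thm:main} are proved in Sections~\ref{sec:simple} and~\ref{sec:finiteness}, which are independent of each other.

\section{PIP surfaces and their tilings}\label{sec:tilings}

Fix a PIP surface $S$. Every compact connected surface occurs: triangulate it and send the vertices to the standard basis of some $\R^d$. We identify a rational point of $S$ with the primitive integer vector on the corresponding ray. A \emph{function} on $S$ is a function on $\widehat S$ that is positively homogeneous of degree one.

\begin{definition}
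A \emph{polygon} is a rational polyhedron $\sigma\subset S$ endowed with a \emph{chart}, i.e.\ a PIP homeomorphism onto the rays of a three-dimensional pointed rational polyhedral cone in $\R^3$, given up to $\GL_3(\Z)$. A \emph{tiling} is a regular cell decomposition of $S$ whose $2$-cells are polygons, whose edges and vertices are their sides and corners, and such that the change of charts along each interior edge is linear.
\end{definition}

Polygons are embedded, but two polygons of a tiling may share several edges or vertices. The chart is part of the data, and linear relations between points of a polygon always refer to it. Tilings exist because $\widehat S$ is the support of a rational fan, and $\PIP(S)$ acts on the set of tilings.

A tiling $P'$ \emph{subdivides} $P$ if each of its polygons lies in a polygon of $P$ and carries the induced chart. The subdivision is \emph{regular}, written $P'\preceq P$, if some continuous function on $S$ is convex on each polygon of $P$, with the polygons of $P'$ as its domains of linearity. Conversely, let $\varphi$ be a continuous function that is convex and piecewise linear on each polygon of $P$, with rational domains of linearity. These domains form a tiling, because their corners inside an edge of $P$ are, on either side, the break points of the restriction of $\varphi$ to this edge.

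\paragraph{Weights.}
Let $V$ be a finite set of rational points containing the vertices of a tiling $P$, and let $t\in\R^V$. If $\sigma$ is a polygon of $P$ and $\ell$ is a linear form on $\sigma$ with $\ell\leq t$ on $V\cap\sigma$, we call $\{v\in V\cap\sigma\mid \ell(v)=t(v)\}$ a \emph{contact set} of $t$ in $\sigma$. The maximum of all these forms is the convex function
$$\varphi_t(x)=\min\Big\{\sum_{v\in V\cap\sigma}c_v\,t(v)\ \Big|\ x=\sum_{v\in V\cap\sigma}c_v\,v,\ c_v\geq0\Big\}.$$
Its restriction to an edge depends only on the weights on this edge. So $\varphi_t$ is a continuous function on $S$, and it defines a tiling $P_t\preceq P$.

\begin{lemma}\label{lem:directed}
The relation $\preceq$ is a partial order in which any two tilings have a common lower bound.
\end{lemma}

\begin{proof}
If $\varphi$ and $\psi$ witness $P'\preceq P$ and $P''\preceq P'$, then $\varphi+\varepsilon\psi$ witnesses $P''\preceq P$ for small $\varepsilon>0$. So $\preceq$ is transitive.

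Let $P_1,P_2$ be two tilings. Each polygon $\sigma$ of $P_1$ can be cut by finitely many rational lines into pieces that lie in polygons of $P_2$ and on which the change of charts is linear, hence in $\GL_3(\Z)$. Given such a line $\{\ell=0\}$, let $V$ consist of the vertices of $P_1$ and of the two points where the line crosses $\partial\sigma$. Set $t=|\ell|$ on $V\cap\sigma$ and $t=0$ elsewhere, so that $\varphi_t=|\ell|$ on $\sigma$. The sum of all these functions defines a tiling $P_3\preceq P_1$ that subdivides $P_2$. Similarly, there is a tiling $P_4\preceq P_2$ that subdivides $P_3$. A function witnessing $P_4\preceq P_2$ also witnesses $P_4\preceq P_3$, hence $P_4\preceq P_1$.
\end{proof}

\paragraph{Marked tilings.}
A \emph{marked tiling} is a pair $Q=(P,M)$, where $M$ is a finite set of rational points, the \emph{marks}, containing the vertices of the tiling $P$. Its \emph{configurations} are the sets $M\cap\sigma$, for $\sigma$ a polygon of $P$, viewed in $\Z^3$ through the chart of $\sigma$. We write $(P',M')\leq(P,M)$ if $P'\preceq P$ and $M'\subset M$. The \emph{relation space} of $Q$ is the subspace of $\R^M$ spanned by the linear relations that hold in its configurations.

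A weight $t\in\R^V$ defines the marked tiling
$$Q_t:=\big(P_t,\{v\in V\mid t(v)=\varphi_t(v)\}\big),$$
whose configurations are the maximal contact sets of $t$. Every $(P',M')\leq(P,V)$ has this form: if $\varphi$ witnesses $P'\preceq P$, take $t=\varphi$ on $M'$ and $t>\varphi$ on $V\setminus M'$.

\begin{prop}\label{prop:secondary}
The marked tilings $Q\leq(P,V)$ form the poset of non-empty faces of a convex polytope, whose dimension is that of the relation space of $(P,V)$. The set $\{t\in\R^V\mid Q_t=Q\}$ is the relative interior of the normal cone of the face $Q$.
\end{prop}

\begin{proof}
For a single polygon $\sigma$, this is the theorem of Gelfand, Kapranov and Zelevinsky on the secondary polytope of $V\cap\sigma$ \cite[Chapter~7]{GKZ}, after rescaling the vectors into an affine plane; see also \cite[Chapter~5]{DRS}. The affine span of this polytope is parallel to the space of linear relations in $V\cap\sigma$. In general, take the Minkowski sum of these polytopes over the polygons of $P$. Its normal fan is the common refinement of their normal fans.
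\end{proof}

In particular, $Q_{t'}\leq Q_t$ whenever $t'$ is close enough to $t$. Every contact set of $t'$ is then contained in a contact set of $t$.

\section{A contractible cell complex}\label{sec:complex}

\subsection{Construction}\label{sec:construction}

A set of primitive vectors in a pointed cone of $\R^3$ is \emph{unimodular} if each of its linearly independent subsets extends to a basis of $\Z^3$. Its elements are distinct and non-zero modulo $2$, so there are at most seven of them. If it contains a basis, all its elements have coordinates $0,\pm1$ in this basis. Hence there are only finitely many unimodular sets of rank three up to $\GL_3(\Z)$.

A marked tiling is \emph{unimodular} if all its configurations are. This property passes to smaller marked tilings. By Proposition~\ref{prop:secondary}, the unimodular marked tilings therefore form the face poset of a regular cell complex whose cells are convex polytopes.

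\begin{definition}
We denote this complex by $\Cx(S)$. The \emph{height} of a cell $Q=(P,M)$ is $h(Q):=\#M$, and $\Cx_N(S)$ is the subcomplex of cells of height at most $N$.
\end{definition}

\begin{lemma}\label{lem:cocompact}
The group $\PIP(S)$ acts on $\Cx_N(S)$ with finitely many orbits of cells and with finite cell-stabilisers.
\end{lemma}

\begin{proof}
Consider a tiling with $n_0$ vertices, $n_1$ edges, $n_2$ polygons and $c$ corners in total. Since $2n_1\geq c\geq3n_2$, we have
\begin{equation}\label{eq:euler}
c\leq 6(n_1-n_2)=6\,(n_0-\chi(S)).
\end{equation}
So the cells of height at most $N$ have finitely many types, where the type records the abstract cell decomposition and, for each polygon, its configuration up to $\GL_3(\Z)$ with labelled corners. An isomorphism of types is realised by a unique homeomorphism that is linear on each polygon, because a linear map on an edge is determined by the images of its endpoints. This homeomorphism is PIP, and both assertions follow.
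\end{proof}

A polygon of a unimodular marked tiling is \emph{plain} if it has exactly three marks; they then form a basis. The vertices of $\Cx(S)$ are the unimodular marked tilings all of whose polygons are plain. We call them \emph{triangulations}. They need not be simplicial complexes. Each of the following moves on a triangulation corresponds to an edge of $\Cx(S)$.

\begin{itemize}
\item \emph{Flip.} Let $abc$ and $abd$ be triangles sharing the edge $ab$, with $c\neq d$. Their union has a unique chart that induces the two given charts and in which $a+b=c+d$. Replace the diagonal $ab$ of this quadrilateral with $cd$.
\item \emph{Blow-up of a triangle.} Subdivide $abc$ at $v=a+b+c$. Conversely, any interior vertex $v$ lying in exactly three triangles can be \emph{blown down}, since their union has a unique compatible chart in which $v$ is the sum of its three neighbours.
\item \emph{Blow-up of an edge.} Subdivide the edge $ab$, and the triangles containing it, at $v=a+b$. Conversely, suppose that $a\neq b$ and that $v$ is either an interior vertex with successive neighbours $a,c,b,d$ or a boundary vertex with successive neighbours $a,c,b$. Then $v$ can be \emph{blown down onto an edge $ab$}, by merging its triangles in pairs with charts in which $v=a+b$.
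\end{itemize}

Notice that these moves are subject to no arithmetic condition, because we are free to choose the chart on the union.

\paragraph{Erasing a vertex.}
Let $v$ be a vertex of a triangulation, and let $w_1,\dots,w_k$, with $k\geq3$, be the other endpoints of the successive edges at $v$. If $v\in\partial S$, we start and end with the boundary edges. Label the corners of an abstract convex $k$-gon with $w_1,\dots,w_k$. A \emph{filling} at $v$ is a decomposition $D$ of this $k$-gon into triangles by diagonals, such that no side and no diagonal joins two equal labels.

Suppose that $D$ is a filling, and choose a triangle $\theta$ of $D$, which must contain the side $w_kw_1$ if $v\in\partial S$. If $k>3$, then $D$ has an ear $w_{i-1}w_iw_{i+1}$ other than $\theta$. Flip $vw_i$ and remove this ear from $D$. Repeat until only $\theta$ is left, and then blow down $v$. We say that $v$ has been \emph{erased} along $(D,\theta)$. The result does not depend on the order in which the ears are removed, since the flips associated to two simultaneous ears involve disjoint pairs of triangles.

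\subsection{Resolution of configurations}

In this subsection, we prove the arithmetic statement on which contractibility rests. We use the following theorem of Howe \cite{Scarf}.

\begin{thm}\label{thm:howe}
Let $\Pi\subset\R^3$ be a convex polytope whose integer points are exactly its vertices. There exist a primitive integer linear form $\lambda$ and an integer $k$ such that $\lambda(\Pi)\subset[k,k+1]$.
\end{thm}

Fix a tiling $P$. A \emph{family} $\F$ assigns to each polygon $\sigma$ of $P$ a finite collection of finite sets of rational points of $\sigma$, closed under taking subsets. These sets are the \emph{members} of $\F$ in $\sigma$.

A \emph{pull} is a pair $(B,v)$, where $B$ is a linearly independent set of rational points in a polygon of $P$, and $v$ is a rational point of this polygon such that
$$v=\sum_{b\in B}\alpha_b\,b,\qquad 0<\alpha_b<1,\qquad\sum_{b\in B}\alpha_b<2.$$
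It is \emph{short} if $\sum\alpha_b\leq1$. Observe that $B$ is not unimodular. If $v$ lies in two polygons, then $B$ lies in a common edge and the relation holds in both charts.

A pull transforms a family as follows. In each polygon containing $v$, every member $A\supset B$ is replaced with the subsets of $A\cup\{v\}$ that do not contain $B$. This operation commutes with unions of families.

\begin{prop}\label{prop:resolution}
Every family can be transformed by finitely many pulls into a family whose members are all unimodular.
\end{prop}

\begin{proof}
Say that a set $A$ is \emph{terminal} if the convex hull of $A\cup\{0\}$ has no integer point other than its vertices. Any two elements of a terminal set extend to a basis, because a lattice triangle with no other integer point generates the lattice of its plane.

\begin{claim}\label{claim:terminal}
Finitely many short pulls make all the members of a family terminal.
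\end{claim}

Write the family as $\F_1\cup\dots\cup\F_r$, where the members of $\F_i$ lie in a single polygon and in a polytope $\Pi_i$ spanned by $0$ and by rational points of this polygon. We apply each pull to every $\F_i$. Short pulls keep the members of $\F_i$ inside $\Pi_i$.

Suppose that $\Pi_1$, say, has an integer point $x$ that is not a vertex. Triangulating $\Pi_1$ from its vertex $0$, we write $x=\sum_{b\in B}\alpha_bb$, where $B$ is an independent set of vertices, $\alpha_b>0$ and $\sum\alpha_b\leq1$. The non-zero vertices are primitive, so $\#B\geq2$. If $v$ is the primitive vector on the ray of $x$, then $(B,v)$ is a short pull. After this pull, each member of $\F_1$ misses some $b\in B$. It thus lies in the convex hull of $0$ and of the primitive points of $\Pi_1$ other than $b$. So we can split $\F_1$ into at most three families whose polytopes have fewer integer points than $\Pi_1$. The other polytopes are unchanged, so the process terminates. This proves the claim.

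Terminal sets may still have large determinants, and we handle them with different containers. Let $\lambda$ be a primitive integer form, let $e\in\Z^3$ satisfy $\lambda(e)=1$, and let $U\subset\ker\lambda$ be a unimodular set. For $u\in U$, set $\mu_u:=\det(e,u,\cdot)$ and choose a non-empty finite interval $I_u\subset\Z$. We call
$$\Sigma:=U\cup\{p\in\Z^3\mid\lambda(p)=1\text{ and }\mu_u(p)\in I_u\text{ for all }u\in U\}$$
a \emph{slab}. Its \emph{size} is $\sum_u\#I_u$, and it is \emph{thin} if $\#I_u\leq2$ for all $u$. For $u,u'\in U$ and $\lambda(p)=\lambda(q)=1$, we have
\begin{equation}\label{eq:slab}
\det(p,u,u')=\mu_u(u')\in\{0,\pm1\},\qquad \det(p,u,q)=\mu_u(q)-\mu_u(p).
\end{equation}
Every terminal set $A$ lies in a slab. Indeed, Theorem~\ref{thm:howe} provides a form $\lambda$ with $\lambda(A)\subset\{0,1\}$, and we take $U=A\cap\ker\lambda$ and large intervals.

\begin{claim}\label{claim:slab}
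If $(B,v)$ is a pull and $B\subset\Sigma$, then $\lambda(v)=1$ and $v\in\Sigma$.
\end{claim}

As $B$ is not unimodular, $B\not\subset U$. So the integer $\lambda(v)=\sum_{b\in B\setminus U}\alpha_b$ lies strictly between $0$ and $2$. It equals $1$, and consequently $\sum_{b\in B\cap U}\alpha_b<1$. By \eqref{eq:slab}, the integer $\mu_u(v)$ differs by less than $1$ from a convex combination of elements of $I_u$. It therefore belongs to $I_u$, as claimed.

By Claim~\ref{claim:terminal}, we may assume that our family is $\F_1\cup\dots\cup\F_r$, where the members of $\F_i$ lie in a single polygon and in a slab $\Sigma_i$. By Claim~\ref{claim:slab}, this remains true after any pull. Suppose that $\Sigma_1$ is not thin, so that $I_u=[i,j]$ with $j-i\geq2$ for some $u$. Call a member $\{u,p,q\}$ of $\F_1$ \emph{extremal} if $\lambda(p)=\lambda(q)=1$, $\mu_u(p)=i$ and $\mu_u(q)=j$.

An extremal triple has determinant $\pm(j-i)$, so there is a non-zero integer point $v=\alpha p+\beta q+\gamma u$ with $\alpha,\beta,\gamma\in[0,1)$. Replacing each non-zero coefficient with its complement to $1$ if necessary, we arrange that $\alpha+\beta+\gamma\leq3/2$. After dividing $v$ by a positive integer, it is primitive. This defines a pull $(B,v)$ with $B\subset\{u,p,q\}$. Claim~\ref{claim:slab} gives $\alpha+\beta=1$, so $\alpha,\beta>0$ and $i<\mu_u(v)<j$. Hence this pull removes an extremal triple from $\F_1$ and creates none.

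After finitely many pulls, $\F_1$ has no extremal triple. Each of its members then misses $u$, or the points with $(\lambda,\mu_u)=(1,i)$, or those with $(\lambda,\mu_u)=(1,j)$. So $\F_1$ splits into three families lying in slabs of smaller size. Iterating, we make all the slabs thin.

Finally, apply Claim~\ref{claim:terminal} again. Every member is now terminal and contained in a thin slab. An independent triple in such a member that meets $U$ has determinant $\pm1$ by \eqref{eq:slab}. One that avoids $U$ spans a triangle with no other integer point in the plane $\{\lambda=1\}$, so it is also a basis. Thus all the members are unimodular.
\end{proof}

\subsection{Contractibility}

Given a tiling $P$, let $\Cx(S,P)$ be the subcomplex of $\Cx(S)$ consisting of the cells $(P',M)$ with $P'\preceq P$.

\begin{prop}\label{prop:fibre}
The complex $\Cx(S,P)$ is contractible.
\end{prop}

We use McCord's theorem \cite[Theorem~2]{McCord}: if a poset $\mathcal Y$ is given the topology whose open sets are the downward closed sets, then the map $|\mathcal Y|\to\mathcal Y$ sending the open simplex $y_0<\dots<y_p$ of the order complex to $y_0$ is a weak homotopy equivalence.

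\begin{proof}
Let $\mathcal Y$ be the face poset of $\Cx(S,P)$, and let $\mathcal X\subset\mathcal Y$ be a finite subposet. Let $V$ be a finite set of rational points containing the vertices of $P$ and the marks of all the elements of $\mathcal X$. Choose a weight in $\R^V$ defining each element of $\mathcal X$. Extend this choice affinely over $|\mathcal X|$, and then over the cone $C$ on $|\mathcal X|$. We obtain a continuous map $s\mapsto t_s$ from $C$ to $\R^V$. By Proposition~\ref{prop:secondary}, $Q_{t_s}=Q_0$ when $s$ lies in the open simplex $Q_0<\dots<Q_p$. In other words, $s\mapsto Q_{t_s}$ restricts to McCord's map on $|\mathcal X|$.

\begin{claim}\label{claim:pull}
Suppose that all the contact sets of all the $t_s$ are members of a family $\F$, and that a pull $(B,v)$ transforms $\F$ into $\F'$. There is a continuous map $s\mapsto t'_s$ from $C$ to $\R^{V\cup\{v\}}$ whose contact sets are members of $\F'$, and such that $Q_{t'_s}=Q_{t_s}$ for $s\in|\mathcal X|$.
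\end{claim}

If $B\not\subset V$, no contact set contains $B$, and it suffices to keep the weights, giving $v$ a large weight if $v\notin V$. Assume that $B\subset V$. For $\varepsilon\geq0$, let $t^\varepsilon_s$ agree with $t_s$ away from $v$, and set
$$t^\varepsilon_s(v):=\min\Big\{t_s(v),\ \sum_{b\in B}\alpha_b\,t_s(b)-\varepsilon\Big\},$$
where the first term is omitted if $v\notin V$. Only the polygons containing $v$ are affected, so we work in one of them.

Let $\ell\leq t^0_s$ be a linear form. Then $\ell\leq t_s$; let $A$ be its contact set for $t_s$. Its contact set for $t_s^0$ lies in $A\cup\{v\}$. If it does not lie in $A$, then $\ell(v)=\sum\alpha_bt_s(b)$, which forces $B\subset A$. So every contact set of $t^0_s$ is either a member of $\F$ or a subset of $A\cup\{v\}$ for some member $A\supset B$. This is an open condition on the weight. As $C$ is compact, it holds for all the $t^\varepsilon_s$ once $\varepsilon$ is small. Moreover, when $\varepsilon>0$, no contact set contains $B$, since this would give $\ell(v)=\sum\alpha_bt_s(b)>t_s^\varepsilon(v)$. Hence all the contact sets are members of $\F'$.

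For $s\in|\mathcal X|$, the contact sets of $t_s$ are unimodular, so they do not contain $B$. Considering a form $\ell\leq t_s$ with $\ell(v)=\varphi_{t_s}(v)$, we get $\sum\alpha_bt_s(b)>\varphi_{t_s}(v)$. By compactness, the difference exceeds $\varepsilon$ on all of $|\mathcal X|$ if $\varepsilon$ is small. Then $t_s^\varepsilon$ and $t_s$ define the same function and the same marks, which proves the claim.

Start with the family of all the subsets of the sets $V\cap\sigma$, and apply Claim~\ref{claim:pull} to the successive pulls given by Proposition~\ref{prop:resolution}. In the end, every $Q_{t_s}$ is unimodular. The resulting map $s\mapsto Q_{t_s}$ from $C$ to $\mathcal Y$ is continuous by the remark following Proposition~\ref{prop:secondary}, and it extends McCord's map on $|\mathcal X|$. Therefore $|\mathcal X|\hookrightarrow|\mathcal Y|$ is null-homotopic. The case where $\mathcal X$ is empty and $C$ is a point shows that $\mathcal Y$ is non-empty. We conclude by Whitehead's theorem.
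\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contractible}]
Forgetting the marks defines an order-preserving map from the face poset of $\Cx(S)$ to the poset of tilings. The preimage of $\{P'\mid P'\preceq P\}$ is contractible for every $P$, by Proposition~\ref{prop:fibre}. According to Quillen's fibre lemma \cite[Proposition~1.6]{Quillen}, such a map is a homotopy equivalence. The poset of tilings is directed by Lemma~\ref{lem:directed}, hence contractible.
\end{proof}

\section{Simplicity}\label{sec:simple}

In this section, $G:=\PIP^+(\Sp^2)$ and $H$ is a non-trivial normal subgroup of $G$. We embed $T=\PIP^+(\Sp^1)$ into $G$ by letting $f$ act on $\R^2\times\R$ as $f\times\mathrm{id}$. The first step is a classical commutator argument; see \cite{Epstein}.

\begin{lemma}\label{lem:containsT}
The subgroup $H$ contains $T$ and $\SL_3(\Z)$.
\end{lemma}

\begin{proof}
Choose $g\in H$ and a non-empty open set $O$ with $gO\cap O=\emptyset$. The element $(x,y,z)\mapsto(x,y,z+|x|+|y|)$ of $G$ has north-south dynamics on $\Sp^2$, and $\SL_3(\Z)$ is transitive on rational points. So $G$ can move every proper closed subset into $O$. Take two non-commuting elements of $T$ supported in a common proper closed arc, and conjugate them simultaneously to elements $f_1,f_2$ supported in $O$. Then $[f_1,f_2]=[[f_1,g],f_2]\in H$, so $H\cap T$ is non-trivial. As $T$ is simple, $T\subset H$. Finally, $T$ contains an elementary matrix, which normally generates $\SL_3(\Z)$.
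\end{proof}

For the rest of the section, we only allow flips between \emph{simplicial} triangulations. Let $v$ be an interior vertex in a simplicial triangulation of a disc, or of a sphere with at least five vertices. A \emph{chord} is an edge joining two non-consecutive neighbours of $v$. By planarity, chords do not cross, so some neighbour of $v$ is \emph{free}, i.e.\ lies on no chord. A filling at $v$ is \emph{admissible} if none of its diagonals joins the endpoints of a chord. The fan of diagonals from a free neighbour is an example. Erasing $v$ along an admissible filling only involves simplicial triangulations.

By erasing all the interior vertices and then flipping to a fan, we see that every simplicial isomorphism between the boundaries of two simplicially triangulated discs extends to a PIP homeomorphism.

\begin{lemma}\label{lem:lune}
Let $K$ be a simplicial triangulation of $\Sp^2$ containing distinct vertices $a,b,x_0,\dots,x_3$ and the six triangles $ax_{i-1}x_i$, $bx_{i-1}x_i$. Let $K_1$ be obtained by blowing down $x_2$ onto an edge $x_1x_3$, and $K_2$ by blowing down $x_1$ onto an edge $x_0x_2$. Some element of $H$ sends $K_1$ to $K_2$, sends $x_1$ to $x_2$, and fixes the other vertices of $K_1$.
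\end{lemma}

\begin{proof}
The six triangles form a disc, whose complement is also a triangulated disc. By the previous remark, up to translating $K$ by an element of $G$, we may assume that $\{a,b\}=\{(0,0,\pm1)\}$, that the $x_i$ lie in the plane $z=0$, and that the six triangles carry the charts induced by $\R^3$. Let $f\in T$ be the identity outside the path $x_0x_1x_2x_3$, and send the edges $x_0x_1,x_1x_3$ of $K_1$ to the edges $x_0x_2,x_2x_3$ of $K_2$, linearly in their charts. Then $f\times\mathrm{id}$ has the required properties.
\end{proof}

Write $K\approx K'$ if two simplicial triangulations of $\Sp^2$ are related by a sequence of flips and of translations by elements of $H$.

\begin{prop}\label{prop:erase}
Let $K$ be a simplicial triangulation of $\Sp^2$ with at least six vertices. The $\approx$-class obtained by erasing a vertex along an admissible filling depends only on the $\approx$-class of $K$. It contains every simplicial triangulation of which $K$ is a blow-up.
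\end{prop}

\begin{proof}
We begin with vertices of degree four.

\begin{claim}\label{claim:four}
Suppose that $v$ has successive neighbours $a,c,b,d$ and that $ab$ is not an edge. Let $K'$ be obtained by flipping $vd$ and blowing down $v$, and let $K''$ be obtained by blowing down $v$ onto an edge $ab$. Then $K'\in HK''$.
\end{claim}

Blow up the edge $vd$ of $K$. In the chart of the flip, the new vertex is $m=v+d=a+b$. Apply Lemma~\ref{lem:lune} to the path $c,v,m,d$. Blowing down $m$ gives back $K$. Blowing down $v$ gives the blow-up of $K'$ along $ab$, because $v=a+b+c=m+c$ in $K'$. So some $g\in H$ sends $K$ to this blow-up, sends $v$ to $m$, and fixes $a,b$. Blowing down onto $ab$ on both sides yields $gK''=K'$.

This proves the claim, and shows that the second assertion of the proposition follows from the first. We prove the first in three steps.

\emph{Independence of $(D,\theta)$.} If $\theta,\theta'$ are adjacent in $D$, we can remove ears until only $\theta\cup\theta'$ is left. By Claim~\ref{claim:four}, both erasures are then $H$-translates of the blow-down of $v$ onto the common diagonal. So the class does not depend on $\theta$. If two admissible fillings differ by one diagonal, we remove ears until only the corresponding quadrilateral is left. The blow-downs of $v$ onto its two diagonals differ by a flip. Finally, every admissible filling can be turned into the fan from a free neighbour $w$ by changes of diagonal that each create a diagonal at $w$, and these preserve admissibility. Denote the resulting class by $\partial(K,v)$. It is unchanged when $(K,v)$ is translated by an element of $H$.

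\emph{Invariance under a flip $K\to K'$.} If the old edge contains $v$, then the flip followed by an admissible erasure of $v$ in $K'$ is an admissible erasure of $v$ in $K$. The case where the new edge contains $v$ is symmetric. Otherwise, the flip takes place outside the star of $v$. It then suffices to find a neighbour of $v$ that is free in both $K$ and $K'$, because erasing along its fan commutes with the flip. This is clear unless both diagonals of the flipped quadrilateral are chords. In that case its four vertices are neighbours of $v$. As $K$ has more than five vertices, some side of the quadrilateral is a chord. Beyond this side, $K$ and $K'$ have the same chords, and an innermost one, possibly the side itself, cuts off a neighbour that is free in both.

\emph{Independence of $v$.} It suffices to compare two adjacent vertices $u,v$, and we may perform flips beforehand. Using the flips of an erasure of $u$ whose triangle $\theta$ contains $v$, we arrange that $u$ has exactly three neighbours $v,a,b$. In the blow-down of $u$, consider the flips of an erasure of $v$ whose triangle $\theta$ contains the side $ab$. They do not involve the triangle $vab$, so they can be performed in $K$. We may thus assume that $v$ has successive neighbours $a,u,b,c$.

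Let $K_u$ be the blow-down of $u$, and let $K_v$ be the blow-down of $v$ onto an edge $cu$. They represent $\partial(K,u)$ and, by Claim~\ref{claim:four}, $\partial(K,v)$. Blow up the edge $ab$ of $K$ at $m=a+b$, and apply Lemma~\ref{lem:lune} to the path $c,v,u,m$. Since $u=m+v$ in $K_u$, the two triangulations in the lemma are the blow-ups of $K_u$ and $K_v$ along $ab$. The element of $H$ relating them fixes $a,b,m$, so it sends $K_u$ to $K_v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Set $a=(1,0,0)$, $b=(0,1,0)$, $c=(-1,0,1)$, $d=(0,-1,1)$ and $v=(0,0,-1)$. Let $K_0$ be the complete fan with triangles $vab$, $vbc$, $vcd$, $vda$, $abc$, $acd$. Combinatorially, it is a bipyramid over the cycle $v,a,c$. So it is a $G$-translate of the fan with poles $(0,0,\pm1)$ and equator $(1,0,0),(0,1,0),(-1,-1,0)$, all of whose symmetries are linear. By Lemma~\ref{lem:containsT}, the stabiliser of $K_0$ in $G$ lies in $H$.

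This stabiliser is transitive on the three edges $va,ac,cv$, which are the only ones that can be flipped. As $a+c=b+d$, flipping $ac$ gives the image of $K_0$ under the element of $\SL_3(\Z)$ that fixes $v$ and permutes $a,b,c,d$ cyclically. Hence the $\approx$-class of $K_0$ is $HK_0$.

Let $g\in G$. By Lemma~\ref{lem:directed} and Proposition~\ref{prop:fibre}, the subcomplexes $\Cx(\Sp^2,K_0)$ and $g\,\Cx(\Sp^2,K_0)$ are connected and intersect. The cells of the former are fans in $\R^3$ refining $K_0$, so its vertices are simplicial triangulations with at least five vertices. The relation space of an edge is spanned by a minimal relation in a unimodular set, which has the form $p=q+r$, $p=q+r+s$ or $p+q=r+s$. In a fan, these points span a single edge or polygon. So $K_0$ and $gK_0$ are joined by flips, blow-ups and blow-downs through simplicial triangulations with at least five vertices.

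By Proposition~\ref{prop:erase}, the $\approx$-class obtained by erasing vertices until five are left is constant along this path. Therefore $gK_0\approx K_0$, so $gK_0\in HK_0$ and $g\in H$.
\end{proof}

\section{Finiteness properties}\label{sec:finiteness}

We return to an arbitrary PIP surface $S$ and to arbitrary triangulations. Our goal is to show that $\Cx_N(S)$ is highly connected when $N$ is large.

\subsection{Description of the descending links}

\begin{definition}
A \emph{site} of a cell $Q=(P,M)$ is a pair $s=(v,\tau)$ such that:
\begin{itemize}
\item $v$ is a vertex of $P$ that lies in at most six polygons, all plain;
\item if $v\in\partial S$, its two neighbours along $\partial S$ are distinct;
\item $\tau$ is a plain polygon that does not contain $v$ but shares an edge with a polygon containing $v$.
\end{itemize}
The \emph{support} of $s$ consists of $\tau$ and of the triangles containing $v$. The \emph{descending link} $\mathfrak L(Q)$ is the simplicial complex whose simplices are the sets of sites whose supports pairwise have no triangle in common.
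\end{definition}

Plain polygons persist in the faces of $Q$, so $\mathfrak L(Q)\subset\mathfrak L(Q')$ whenever $Q'\leq Q$.

\begin{lemma}\label{lem:path}
Given a site $(v,\tau)$, the vertex $v$ can be blown down after a sequence of flips inside the support, each performed in a quadrilateral having $v$ as a vertex.
\end{lemma}

\begin{proof}
Write $\tau=abc$, where $ab$ is shared with a triangle $vab$, and flip $ab$. The list $w_1,\dots,w_k$ of the neighbours of $v$ now contains three distinct vertices, and cyclically consecutive terms are distinct. It suffices to show that such a list admits a filling, since we can then erase $v$.

If some label occurs only once, take the fan from it. Otherwise, as the list does not alternate between two labels, there are three consecutive distinct labels $w_{i-1},w_i,w_{i+1}$. Cut off this ear. The shorter list has the same set of labels, and we conclude by induction.
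\end{proof}

Fix such a sequence for each site $s=(v,\tau)$, depending only on $s$ and on its support. We regard it as a subdivision $I_s$ of $[0,1]$. A vertex of $I_s$ prescribes a triangulation of the support: the original one at $0$, and one without $v$ at $1$. An edge of $I_s$ prescribes a marked tiling of the support with a single non-plain polygon. This polygon has four marks, and their linear relation involves $v$. The edges shared with polygons outside the support keep their linear structure throughout.

Let $L(Q)$ be the subcomplex of $\prod_s I_s$ formed by the points whose non-zero coordinates are indexed by a simplex of $\mathfrak L(Q)$ or by the empty set. Let $L^-(Q)\subset L(Q)$ be the subcomplex where some coordinate equals $1$. Then $L^-(Q)$ is homeomorphic to $\mathfrak L(Q)$, and $L(Q)$ is the cone over it with apex $0$. Given a cell $x=(x_s)$ of $L(Q)$, let $Q\cdot x$ be the cell of $\Cx(S)$ obtained from $Q$ by modifying the support of each site with $x_s\neq0$ as prescribed by $x_s$.

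\begin{lemma}\label{lem:order}
If $Q'\leq Q$ and if $x'\leq x$ are cells of $L(Q)$, then $Q'\cdot x'\leq Q\cdot x$. Moreover $h(Q\cdot x)\leq h(Q)$, with strict inequality if $x$ lies in $L^-(Q)$.
\end{lemma}

\begin{proof}
The assertion about heights is clear. Write $Q=(P,M)$ and $Q'=Q_t$ with $t\in\R^M$, and restrict $t$ to the marks of $Q\cdot x$. On the polygons outside the modified supports, this weight still induces $Q'$. It never subdivides a plain polygon. It remains to consider the sites $s=(v,\tau)$ for which $x_s$ is an edge.

The subdivision of the non-plain polygon of $x_s$ is determined by the sign of its unique relation evaluated on $t$. This relation involves $v$, so we can change $t(v)$ in order to obtain $x'_s$. Since $v$ lies in no polygon outside the support of $s$, these changes affect nothing else. The resulting weight on $Q\cdot x$ defines $Q'\cdot x'$.
\end{proof}

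\subsection{Connectedness of the descending links}

\begin{prop}\label{prop:links}
For every $n\geq1$, there exists $N_0$ such that $\mathfrak L(Q)$ is $(n-1)$-connected for every cell $Q$ of dimension at most $n$ and height at least $N_0$.
\end{prop}

The \emph{independence complex} of a graph has as simplices the sets of pairwise non-adjacent vertices. The next lemma is well known (see for instance \cite{Engstrom}); we recall its short proof.

\begin{lemma}\label{lem:independence}
Let $k\geq-1$ and $\delta\geq1$. If a finite graph has degree at most $\delta$ and more than $2\delta(k+1)$ vertices, then its independence complex is $k$-connected.
\end{lemma}

\begin{proof}
For $k=-1$, the complex is non-empty. For $k\geq0$, fix a vertex and delete its neighbours. The independence complex becomes a cone. Now put the neighbours back one at a time. At each step, we cone off the independence complex of a graph obtained by deleting at most $2\delta$ vertices, which is $(k-1)$-connected by induction. This preserves $k$-connectedness.
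\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:links}]
A triangle lies in the support of at most $3\cdot6+3=21$ sites, and a support has at most seven triangles. So $\mathfrak L(Q)$ is the independence complex of a graph of degree at most $147$. By Lemma~\ref{lem:independence}, it suffices to show that the number of sites tends to infinity with $h(Q)$.

\begin{claim}\label{claim:plain}
At most $4n$ marks of $Q$ are not vertices, and the number of non-plain polygons is bounded in terms of $n$ and $S$.
\end{claim}

The relation space of $Q$ has a basis of at most $n$ minimal relations, each involving at most four marks. So the set $W$ of the marks involved in some relation has size at most $4n$. It contains all the marks that are not vertices, and these lie in at most $8n$ polygons. Every other non-plain polygon has at least three vertices in $W$. Choose $m$ such that the complete bipartite graph $K_{3,m}$ does not embed in $S$. Fewer than $m$ polygons can share three given vertices, so there are at most $8n+m\binom{4n}{3}$ non-plain polygons. This proves the claim.

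The tiling therefore has $n_0\geq h(Q)-4n$ vertices. By \eqref{eq:euler}, at least $(n_0+6\chi(S))/7$ of them lie in at most six polygons. Discard those that lie on a non-plain polygon, on a polygon sharing an edge with a non-plain polygon, or on a boundary component with only two vertices. As polygons have at most seven sides, Claim~\ref{claim:plain} shows that boundedly many vertices are discarded.

Let $v$ be one of the remaining vertices. If $n_0$ is large, some polygon does not contain $v$. Since $S$ is connected, there is such a polygon $\tau$ that shares an edge with a polygon containing $v$. Then $(v,\tau)$ is a site.
\end{proof}

\subsection{PIP groups of surfaces}

The following statement takes the place of the usual Morse lemma.

\begin{prop}\label{prop:morse}
Let $n\geq1$, and let $N_0$ be given by Proposition~\ref{prop:links}. For every $N\geq N_0$, the pair $(\Cx_N(S),\Cx_{N-1}(S))$ is $n$-connected.
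\end{prop}

\begin{proof}
Let $Y$ be the $n$-skeleton of $\Cx_N(S)$, and set $Y^-:=Y\cap\Cx_{N-1}(S)$. Since $L(Q)\subset L(Q')$ whenever $Q'\leq Q$, we can form the regular cell complexes
$$E:=\bigcup_{Q\subset Y}Q\times L(Q)\quad\text{and}\quad E^-:=\bigcup_{Q\subset Y^-}Q\times L(Q)\ \cup\ \bigcup_{Q\subset Y}Q\times L^-(Q).$$
The complex $E$ is obtained from $E^-$ by going through the cells $Q\subset Y$ of height $N$ by increasing dimension, and gluing $Q\times L(Q)$ along
$$\big(\partial Q\times L(Q)\big)\cup\big(Q\times L^-(Q)\big).$$
For such a cell, $L(Q)$ is contractible and $L^-(Q)$ is $(n-1)$-connected by Proposition~\ref{prop:links}. Up to homotopy, $L(Q)$ is thus obtained from $L^-(Q)$ by attaching cells of dimension greater than $n$, and the same holds for each of our gluings. Hence $(E,E^-)$ is $n$-connected.

By Lemma~\ref{lem:order}, the map $(Q,x)\mapsto Q\cdot x$ preserves the order of faces. Passing to barycentric subdivisions, it induces a continuous map of pairs
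$$(E,E^-)\longrightarrow(\Cx_N(S),\Cx_{N-1}(S)),$$
whose restriction to $(Y,Y^-)\times\{0\}$ is the inclusion.

Now consider a map from a disc of dimension at most $n$ to $\Cx_N(S)$ that sends the boundary into $\Cx_{N-1}(S)$. By cellular approximation, it is homotopic as a map of pairs to a map into $(Y,Y^-)$. So it factors up to homotopy through the $n$-connected pair $(E,E^-)$, and it can be compressed into $\Cx_{N-1}(S)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $n\geq2$. By Proposition~\ref{prop:morse}, the pair $(\Cx(S),\Cx_{N_0}(S))$ is $n$-connected. As $\Cx(S)$ is contractible by Theorem~\ref{thm:contractible}, the complex $\Cx_{N_0}(S)$ is $(n-1)$-connected. A group acting cellularly on an $(n-1)$-connected complex with finitely many orbits of cells and finite cell-stabilisers is of type $F_n$ \cite[Propositions~1.1 and~3.1]{Brown}. By Lemma~\ref{lem:cocompact}, this applies to $\PIP(S)$. Since $n$ is arbitrary, $\PIP(S)$ is of type $F_\infty$.
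\end{proof}

\addcontentsline{toc}{section}{References}
{\footnotesize
\begin{thebibliography}{GKZ94}

\bibitem[Bey77]{Beynon} W.~M. Beynon. Applications of duality in the theory of finitely generated lattice-ordered abelian groups. \emph{Canad. J. Math.} 29, 1977.

\bibitem[BG84]{BG} K.~S. Brown and R.~Geoghegan. An infinite-dimensional torsion-free $FP_\infty$ group. \emph{Invent. Math.} 77, 1984.

\bibitem[Bri04]{Brin} M.~G. Brin. Higher dimensional Thompson groups. \emph{Geom. Dedicata} 108, 2004.

\bibitem[Bro87]{Brown} K.~S. Brown. Finiteness properties of groups. \emph{J. Pure Appl. Algebra} 44, 1987.

\bibitem[CFP96]{CFP} J.~W. Cannon, W.~J. Floyd and W.~R. Parry. Introductory notes on Richard Thompson's groups. \emph{Enseign. Math.} 42, 1996.

\bibitem[Dan83]{Danilov} V.~I. Danilov. The birational geometry of toric $3$-folds. \emph{Math. USSR-Izv.} 21, 1983.

\bibitem[DRS10]{DRS} J.~A. De Loera, J.~Rambau and F.~Santos. \emph{Triangulations}. Springer, 2010.

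\bibitem[Eng08]{Engstrom} A.~Engstr\"om. Independence complexes of claw-free graphs. \emph{European J. Combin.} 29, 2008.

\bibitem[Eps70]{Epstein} D.~B.~A. Epstein. The simplicity of certain groups of homeomorphisms. \emph{Compositio Math.} 22, 1970.

\bibitem[GKZ94]{GKZ} I.~M. Gelfand, M.~M. Kapranov and A.~V. Zelevinsky. \emph{Discriminants, resultants, and multidimensional determinants}. Birkh\"auser, 1994.

\bibitem[GLU20]{GLU} A.~Genevois, A.~Lonjou and C.~Urech. Asymptotically rigid mapping class groups I: Finiteness properties of braided Thompson's and Houghton's groups. arXiv:2010.07225, 2020.

\bibitem[McC66]{McCord} M.~C. McCord. Singular homology groups and homotopy groups of finite topological spaces. \emph{Duke Math. J.} 33, 1966.

\bibitem[Mor96]{Morelli} R.~Morelli. The birational geometry of toric varieties. \emph{J. Algebraic Geom.} 5, 1996.

\bibitem[Nar24]{Nariman} S.~Nariman. PL homeomorphisms of surfaces and codimension $2$ PL foliations. \emph{Compos. Math.} 160, 2024.

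\bibitem[OC26]{Oda} \emph{Oda's conjecture in dimension 3}. Preprint, arXiv:2612.15257, 2026.

\bibitem[Qui78]{Quillen} D.~Quillen. Homotopy properties of the poset of nontrivial $p$-subgroups of a group. \emph{Adv. Math.} 28, 1978.

\bibitem[Sca85]{Scarf} H.~E. Scarf. Integral polyhedra in three space. \emph{Math. Oper. Res.} 10, 1985.

\bibitem[Ste92]{Stein} M.~Stein. Groups of piecewise linear homeomorphisms. \emph{Trans. Amer. Math. Soc.} 332, 1992.

\bibitem[W\l o97]{Wlo} J.~W\l odarczyk. Decomposition of birational toric maps in blow-ups and blow-downs. \emph{Trans. Amer. Math. Soc.} 349, 1997.

\end{thebibliography}}

\end{document}
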